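\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\newtheorem{alphcor}[alphtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\title[Inaccessible relatively hyperbolic groups]{Inaccessibility for finitely presented relatively hyperbolic groups}
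\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a compact, non-positively curved square complex whose fundamental group $G$ is hyperbolic relative to a copy of $\Z^2$ and a copy of $G$ itself. It follows that $G$ has no finest peripheral structure, and that every peripheral structure on $G$ contains a relatively hyperbolic group. Since $G$ is finitely presented and torsion-free, this answers both parts of a question of Behrstock, Dru\c{t}u, and Mosher. Thus neither Dunwoody's accessibility theorem nor Grushko's theorem extends from splittings to relative hyperbolicity.
\end{abstract}

\maketitle

\section{Introduction}

Wall conjectured that a finitely generated group cannot be split over finite subgroups indefinitely \cite{Wal71}. This \emph{accessibility} holds for torsion-free groups by Grushko's theorem, and for finitely presented groups by a theorem of Dunwoody \cite{Dun85}, who later showed that it fails in general \cite{Dun93}. Thomassen and Woess proved that it is a quasi-isometry invariant \cite{TW93}. Recently, MacManus extended their theory to graphs carrying a system of peripheral subsets \cite{Mac26}. Among other things, he showed that accessibility relative to a family of subgroups is preserved by those quasi-isometries which respect the peripheral cosets.

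That theory takes the peripheral subgroups as given. The best-studied source of them is relative hyperbolicity, and here there is a second accessibility problem, which concerns the peripheral subgroups themselves. Call a finite family $\cP$ of subgroups of $G$ a \emph{peripheral structure} if $G$ is hyperbolic relative to $\cP$. An infinite group is \emph{relatively hyperbolic} if it has a peripheral structure consisting of proper subgroups, and is \emph{NRH} otherwise. If a member of $\cP$ is relatively hyperbolic, then it can be replaced by its own peripheral subgroups, just as a vertex group with more than one end can be split further. One would like this process to reach an end.

\begin{definition}[Peripheral accessibility]
A finitely generated group is \emph{peripherally accessible} if it has a peripheral structure all of whose infinite members are NRH.
\end{definition}

Behrstock, Dru\c{t}u, and Mosher showed that a structure of this kind is canonical \cite[\S4]{BDM09}. It \emph{refines} every other peripheral structure $\cP$, meaning that each of its infinite members is conjugate into a member of $\cP$. Moreover, its cosets are respected by every quasi-isometry, so the proviso in MacManus' invariance theorem holds automatically. Such structures are known to exist in many classes of groups, for example in all Coxeter groups \cite{BHS17}. On the other hand, Dunwoody's inaccessible group is not peripherally accessible \cite[\S6]{BDM09}. This example relies on splittings over ever larger finite subgroups, which prompted the following.

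\begin{question}[{Behrstock--Dru\c{t}u--Mosher \cite[Question~1.5]{BDM09}}]\label{q:bdm}
Is there a finitely presented relatively hyperbolic group which is not peripherally accessible? Is there a torsion-free one?
\end{question}

Matsuda, Oguni, and Yamagata gave torsion-free groups with no finest peripheral structure, but their examples are infinite free products and are not finitely generated \cite[App.~A]{MOY11}. We answer both parts of Question~\ref{q:bdm} with a single group, by proving the following self-similarity theorem.

\begin{alphtheorem}\label{thm:main}
Let $a \geq 1$ and $b \geq 0$ be integers with $a+b \geq 2$. There is a compact, connected, non-positively curved square complex whose fundamental group $G$ is not hyperbolic, and has a peripheral structure consisting of $a$ subgroups isomorphic to $G$ and $b$ subgroups isomorphic to $\Z^2$.
\end{alphtheorem}

By Grushko's theorem, no non-trivial finitely generated group satisfies $G \cong G \ast \Z^2$ or $G \cong G \ast G$. Theorem~\ref{thm:main} says that the relatively hyperbolic versions of both equations can be solved, even among two-dimensional CAT(0) groups. Iterating the first of them gives the following.

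\begin{alphcor}\label{cor:bdm}
There is a torsion-free, finitely presented, relatively hyperbolic group $G$, acting freely and cocompactly on a CAT(0) square complex, such that:
\begin{enumerate}
\item For every $k$, some peripheral structure on $G$ has $k$ members isomorphic to $\Z^2$.
\item No peripheral structure on $G$ refines all the others.
\item $G$ is not peripherally accessible.
\end{enumerate}
\end{alphcor}

Unlike in Dunwoody's group, splittings over finite subgroups are not the cause.

\begin{alphcor}\label{cor:one-ended}
There is a one-ended, torsion-free, finitely presented group which is not peripherally accessible.
\end{alphcor}

To prove Theorem~\ref{thm:main}, we build a square complex $X$ and an immersion into $X$ of a subdivision of $X$ itself. The complex is specified by a \emph{design}: a grid in which each cell carries some variables and equations. The cells of $X$ are the local solutions of these equations over a finite alphabet. There are two main steps.

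In Section~\ref{sec:forget} we show that variables can be \emph{forgotten} over a carefully chosen pattern of rectangles. This folds the complex onto a new one, whose fundamental group is hyperbolic relative to that of the old one. By repeating this, any design can be reduced to one with at most $306$ variables per cell. In Section~\ref{sec:universal} we construct a single \emph{universal} design which, for a suitable alphabet, contains a subdivided copy of any design with at most $306$ variables per cell. The theorem follows by applying the second step to the reduction of the universal design.

The idea of a finite set of local rules which simulates itself at a larger scale comes from the fixed-point tile sets of Durand, Romashchenko, and Shen \cite{DRS12}. The link between deterministic tile sets and non-positively curved square complexes appears in work of Kari and Papasoglu \cite{KP99}. Our forgetting operation is modelled on the gluing of chambers along mirrors in the theory of right-angled reflection groups and buildings, and Lemma~\ref{lem:no-trap} plays the role of the `no-square' condition there; see \cite{Dav08,Cap09}. We use no results from these sources. Apart from standard facts, our only outside tool is a theorem of Genevois on cone-offs of cube complexes \cite{Gen21}.

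\section{Preliminaries}

\subsection{Relative hyperbolicity}

We use Bowditch's definition \cite{Bow12}. A finitely generated group $G$ is \emph{hyperbolic relative to} a finite family $\cP$ of finitely generated subgroups if it acts on a connected, fine, hyperbolic graph, with finite edge stabilisers and finitely many orbits of edges, so that the infinite members of $\cP$ are the stabilisers of a set of orbit representatives for the vertices of infinite valence. Finite members of $\cP$ play no role. We allow $\cP = \{G\}$ and $\cP = \emptyset$.

\begin{proposition}\label{prop:rh}
Let $\cP$ be a peripheral structure on $G$.
\begin{enumerate}
\item\label{rh:malnormal} The members of $\cP$ are undistorted, and conjugates of distinct members have finite intersection \cite{Osi06}.
\item\label{rh:refine} Replacing members of $\cP$ by peripheral structures on them yields a peripheral structure on $G$ \cite[Cor.~1.14]{DS05}. In particular, hyperbolic members may be deleted.
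\item\label{rh:nrh} Every finitely generated, undistorted, NRH subgroup of $G$ is conjugate into a member of $\cP$ \cite[\S4]{BDM09}.
\end{enumerate}
\end{proposition}

We will also use that $\Z^2$ is NRH, and that a finitely generated free product $G_1 \ast \dots \ast G_k \ast F$, with $F$ free, is hyperbolic relative to the $G_i$. The next definition lets us work with disconnected spaces.

\begin{definition}[Peripheral map]
A map $f : Y \to Z$ of finite complexes is \emph{peripheral} if it is $\pi_1$-injective on each component of $Y$ and, for each component $Z_0$ of $Z$, the fundamental groups of the components of $f^{-1}(Z_0)$ form a peripheral structure on $\pi_1(Z_0)$.
\end{definition}

By Proposition~\ref{prop:rh}(\ref{rh:refine}), a composition of peripheral maps is peripheral.

\subsection{Square complexes}

We refer to \cite{BH99,Wis12} for background. Let $\T_n = \R^2/n\Z^2$, tiled by unit squares. Cells are closed. A \emph{complex over $\T_n$} is a finite, possibly disconnected, square complex $Z$ with a combinatorial map to $\T_n$. Its edges are horizontal or vertical, so its vertex links are bipartite. Hence $Z$ is non-positively curved if and only if no two distinct squares share both edges at a corner. We write $Z^{(m)}$ for the subdivision of $Z$ in which each edge is cut into $m$ edges and each square into $m^2$ squares.

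A \emph{plane} in $Z$ is a locally injective combinatorial map $\R^2 \to Z$. If $Z$ is non-positively curved then every plane is a local isometry, because a 4-cycle in a bipartite graph has no diagonals.

In a CAT(0) square complex we measure distances in the 1-skeleton, and write $N(H)$ for the carrier of a hyperplane $H$. A \emph{flat rectangle} is an isometrically embedded subcomplex $[0,k] \times [0,l]$, and is \emph{$L$-thick} if $k, l \geq L$. We will use the following standard facts about convex subcomplexes $C$ and $C'$.
\begin{itemize}
\item If $C \cap C' \neq \emptyset$, then every hyperplane crossing both $C$ and $C'$ crosses $C \cap C'$.
\item If $C \cap C' = \emptyset$, then they are separated by a hyperplane whose carrier meets $C$.
\item If $H$ crosses $C$, then every edge dual to $H$ with an endpoint in $C$ lies in $C$.
\end{itemize}

\subsection{A criterion for a map to be peripheral}

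We recall the following.

\begin{theorem}[{Genevois \cite[Thms.~1.4 and 1.7]{Gen21}}]\label{thm:genevois}
Let $X$ be a uniformly locally finite CAT(0) cube complex and $\mathcal C$ a collection of convex subcomplexes. Let $\widehat X$ be the graph obtained from the 1-skeleton of $X$ by adding, for each $C \in \mathcal C$, a vertex adjacent to all vertices of $C$.
\begin{enumerate}
\item If, for some $L$, the $L$-thick flat rectangles of $X$ have uniformly bounded diameter in $\widehat X$, then $\widehat X$ is hyperbolic.
\item If each edge lies in finitely many members of $\mathcal C$, and the number of hyperplanes crossing two distinct members is uniformly bounded, then $\widehat X$ is fine.
\end{enumerate}
\end{theorem}

Let $f : Y \to Z$ be a combinatorial local isometry of non-positively curved complexes over $\T_n$, and let $\widetilde Z$ be the universal cover of a component of $Z$. A \emph{chamber} is a component of the pullback $Y \times_Z \widetilde Z$. Each chamber is the universal cover of a component of $Y$, and embeds in $\widetilde Z$ as a convex subcomplex. We regard it as such.

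\begin{proposition}\label{prop:criterion}
Suppose that there is an integer $D$ such that, for every component of $Z$, the following hold:
\begin{enumerate}
\item\label{c:meet} The intersection of two distinct chambers has diameter at most $D$.
\item\label{c:carrier} If a hyperplane $H$ does not cross a chamber $C$, then $C \cap N(H)$ has diameter at most $D$.
\item\label{c:plane} Every plane in $Z$ lifts to $Y$.
\end{enumerate}
Then $f$ is peripheral.
\end{proposition}

\begin{proof}
We may assume that $Z$ is connected. Let $C$, $C'$ be distinct chambers. If they meet, then a hyperplane crossing both crosses $C \cap C'$. If not, choose a hyperplane $H$ separating them whose carrier meets $C$. A hyperplane crossing both chambers must cross $H$, and so crosses $C \cap N(H)$. In either case, the number of such hyperplanes is uniformly bounded, by (\ref{c:meet}) and (\ref{c:carrier}).

Suppose that a flat rectangle $R$ shares a $(D+1) \times (D+1)$ square with a chamber $C$. Let $R'$ be a maximal subrectangle of $R$ which contains this square and lies in $C$. If $R' \neq R$, then some side of $R'$ borders a further row of squares of $R$. By (\ref{c:carrier}), the hyperplane running along this row crosses $C$. So the row lies in $C$, contradicting maximality. Thus $R \subset C$.

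It follows that every sufficiently thick flat rectangle lies in a chamber. Indeed, otherwise take ever thicker counterexamples, and translate their centres into a fixed compact set. A subsequence converges to a plane in $\widetilde Z$, which lies in a chamber by (\ref{c:plane}). Some of the rectangles then share a $(D+1) \times (D+1)$ square with this chamber, a contradiction.

Bounded chambers are uniformly bounded, so sufficiently thick flat rectangles lie in unbounded chambers. By Theorem~\ref{thm:genevois}, the cone-off of $\widetilde Z$ over the unbounded chambers is fine and hyperbolic. The group $\pi_1(Z)$ acts on it with trivial edge stabilisers and finitely many orbits of edges. The orbits of cone vertices correspond to the components of $Y$ with infinite fundamental group, and these groups are their stabilisers.
\end{proof}

\section{Designs}\label{sec:designs}

In this section we set up a language for describing square complexes. A design will be a purely formal object, which makes no reference to an alphabet. This allows us to choose the alphabet last.

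\subsection{Terms and alphabets}

A \emph{term} is a formal expression built from variables and integers using four binary operation symbols $+$, $-$, $\times$, and $\star$. Variables and integers have \emph{depth} $0$, and applying an operation to terms of depth at most $d$ gives a term of depth at most $d+1$. An \emph{equation} is a formal expression $x = t$, where $x$ is a variable and $t$ has depth at most $1$. So an equation involves at most three variables.

An \emph{alphabet} is a finite ring $A = \Z/N\Z$ together with an arbitrary function $\star : A \times A \to A$. Terms are evaluated in $A$ in the obvious way. One should think of $\star$ as a look-up table.

\subsection{Designs and their realisations}

For cells $\sigma$, $\tau$ of $\T_n$, write $\sigma \prec \tau$ if $\sigma$ is a face of $\tau$ of codimension one. The \emph{line} of such a pair is the unique grid line which contains $\sigma$ but not $\tau$.

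\begin{definition}[Design]
Let $n \geq 4$ be even. A \emph{design} $\cD$ on $\T_n$ assigns to each cell $\sigma$ a finite set $V(\sigma)$ of variables, said to be \emph{visible} on $\sigma$, and a set $E(\sigma)$ of equations in these variables, such that $V(\sigma) \subset V(\tau)$ and $E(\sigma) \subset E(\tau)$ whenever $\sigma \subset \tau$. It also assigns to each pair $\sigma \prec \tau$ a \emph{pivot} $\pi(\tau,\sigma)$, which is either an element of $V(\tau) \setminus V(\sigma)$ or the integer $0$. We require the following.
\begin{enumerate}
\item[(D1)] Each $E(\sigma)$ contains at most $20$ equations.
\item[(D2)] If $\sigma \prec \tau$, then $V(\tau) \setminus V(\sigma)$ has at most two elements. Each of them, other than the pivot, is the left side of an equation in $E(\tau)$ whose right side involves only the pivot and variables in $V(\sigma)$.
\item[(D3)] Let $e$, $f$ be edges of a square $\tau$ which meet at a corner $w$, and write $p = \pi(\tau,e)$ and $q = \pi(f,w)$. Then either $p = q$, or $p = 0$ and $q \in V(e)$, or $E(\tau)$ contains an equation $p = q \pm z$ with $z \in V(e)$.
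\end{enumerate}
The \emph{width} of $\cD$ is the maximum of $|V(\sigma)|$ over all cells.
\end{definition}

Note that the two pairs in (D3) have the same line.

Given an alphabet $A$, the \emph{realisation} $\cD(A)$ is the following complex over $\T_n$. Its cells over $\sigma$ are the assignments $V(\sigma) \to A$ which satisfy $E(\sigma)$, and the faces of a cell are its restrictions.

\begin{example}
If the same $k$ variables are visible everywhere and there are no equations, then $\cD(A)$ is a disjoint union of $|A|^k$ tori. For $k = 0$ we obtain the \emph{empty design}, whose realisation is a single torus.
\end{example}

\begin{proposition}\label{prop:npc}
Every realisation of a design is non-positively curved.
\end{proposition}

\begin{proof}
In the notation of (D3), the edges over $e$ and $f$ of a square over $\tau$ determine the value of $p$. By (D2), they then determine the square.
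\end{proof}

A design on $\T_n$ can be \emph{subdivided} to give a design on $\T_n^{(m)} \cong \T_{mn}$. Each new cell inherits the variables and equations of its \emph{carrier}, the smallest old cell containing it. Let $\sigma \prec \tau$ be new cells. If their line is not an old grid line, then they have the same carrier, and we set the pivot to be $0$. Otherwise their carriers also satisfy $\prec$, and we use the pivot of the carriers. Conditions (D1) and (D2) are inherited. In (D3) we have $p = q$ unless $w$ is an old vertex, in which case the condition is again inherited. The realisation of the subdivided design is $\cD(A)^{(m)}$.

\section{Forgetting variables}\label{sec:forget}

For the rest of the paper, set $K = 306$. The goal of this section is the following.

\begin{theorem}\label{thm:reduce}
For every design $\cD$ there are a design $\cD'$ of width at most $K$ and an integer $m \geq 1$ such that, for every alphabet $A$, there is a locally injective, peripheral, combinatorial map $\cD(A)^{(m)} \to \cD'(A)$.
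\end{theorem}

\subsection{Bricks}

Rescale the grid so that its vertex set is $8\Z^2$. We call these vertices, and the grid lines and cells they span, \emph{old}. The plane is tiled by the $8\Z^2$-translates of the rectangles
\begin{gather*}
B_1 = [-2,2] \times [-1,1], \quad B_2 = [2,6] \times [-1,1], \quad B_3 = [-1,1] \times [1,7], \\
B_4 = [1,3] \times [1,4], \quad B_5 = [3,7] \times [1,4], \\
B_6 = [1,5] \times [4,7], \quad B_7 = [5,7] \times [4,7].
\end{gather*}
See Figure~\ref{fig:bricks}. Enlarge $B_i$ by moving each of its sides outwards by $i/16$. The translates of these seven enlarged rectangles by an old vertex $v$ are called the \emph{bricks at $v$}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.45]
\foreach \y in {0,8}{
  \draw (-2,\y-1) rectangle (2,\y+1);
  \draw (2,\y-1) rectangle (6,\y+1);
  \draw (6,\y-1) rectangle (10,\y+1);
  \draw[dashed,gray] (-2.7,\y) -- (10.7,\y);
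  \draw[dashed,gray] (\y,-1.7) -- (\y,9.7);
  \draw (\y-1,1) rectangle (\y+1,7);
}
\draw (1,4) -- (7,4);
\draw (3,1) -- (3,4);
\draw (5,4) -- (5,7);
\foreach \i/\x/\y in {1/0/0,2/4/0,3/0/4,4/2/2.5,5/5/2.5,6/3/5.5,7/6/5.5}
  \node[fill=white,inner sep=1pt] at (\x,\y) {$B_{\i}$};
\end{tikzpicture}
\caption{The bricks before enlargement. Old lines are dashed.}
\label{fig:bricks}
\end{figure}

The bricks are subcomplexes of the $128$-fold subdivision of the old grid. They cover the plane, and the following properties are immediate.
\begin{enumerate}
\item[(B1)] The bricks at $v$ lie in the open star $v + (-8,8)^2$.
\item[(B2)] No side of a brick lies on an old line.
\item[(B3)] Parallel sides of distinct bricks are disjoint.
\end{enumerate}

Let $R$ be a rectangle of positive width and height. Say that a side of $R$ is \emph{guarded} if it is contained in a side of a brick, and this brick lies on the opposite side from $R$. The pattern was chosen for the following property.

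\begin{lemma}\label{lem:no-trap}
There is no rectangle $R$ such that every side of $R$ is either guarded or contained in an old line, and at least one horizontal side and one vertical side are guarded.
\end{lemma}

\begin{proof}
Suppose that $R$ exists, and round all coordinates to the nearest integer. This returns the bricks to their original size, preserves containments of intervals, and only enlarges $R$. So we may assume that $R = I \times J$ is such a rectangle for the original tiling. Since a vertical side is guarded, after translating we have $J \subset [-1,1]$ or $J \subset [1,7]$.

\textbf{Case 1.} Suppose $J \subset [-1,1]$. The endpoints of $I$ are congruent to $0$, $2$, or $6$ modulo $8$, so $I$ contains an $8\Z$-translate of $[0,2]$, $[2,6]$, or $[6,8]$. A guarded horizontal side is guarded by a translate of one of $B_3, \ldots, B_7$. So $I$ lies in an $8\Z$-translate of $[-1,1]$, $[1,3]$, $[3,7]$, $[1,5]$, or $[5,7]$. This is impossible.

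\textbf{Case 2.} Suppose $J \subset [1,7]$. Both horizontal sides are then guarded, so the endpoints of $J$ lie in $\{1,4,7\}$. The tiling is invariant under $(x,y) \mapsto (8-x,8-y)$, so we may assume that $J$ is $[1,4]$ or $[1,7]$. The endpoints of $I$ are then congruent to $0$, $1$, $3$, or $7$ modulo $8$. Since the bottom side is guarded, after translating we have $I \subset [-2,2]$ or $I \subset [2,6]$. This forces $I \subset [-1,1]$, so $R \subset B_3$. The top side cannot pass through the interior of $B_3$, so $J = [1,7]$. But no tile adjacent to $B_3$ contains a whole vertical side of $B_3$. So no vertical side of $R$ is guarded, a contradiction.
\end{proof}

\subsection{Forgetting over bricks}

Let $\cD$ be a design on $\T_n$, and project the bricks to $\T_n$. Call a variable \emph{idle} at an old vertex $v$ if it is visible on $v$ and occurs in no equation of any of the four old squares containing $v$. A \emph{labelling} assigns to some of the bricks $B$ a variable $\alpha_B$, such that $\alpha_B$ is idle at the vertex of $B$, and distinct labelled bricks which meet have distinct labels.

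Fix a labelling. Subdivide $\cD$ by a factor of $128$, and write $V$ and $E$ for the data of the subdivided design. Cells now refer to the subdivision. By (B1), the variable $\alpha_B$ is visible on every cell which meets $B$, and occurs in none of the equations of such a cell. Define
$$
V^-(\sigma) = V(\sigma) \setminus \{\alpha_B : \text{$B$ is labelled and $\sigma \subset B$}\}.
$$
Thus, if $\sigma$ meets a labelled brick $B$, then $\alpha_B \in V^-(\sigma)$ if and only if $\sigma \not\subset B$.

\begin{lemma}\label{lem:forget-design}
With suitable pivots, $V^-$ and $E$ form a design $\cD^-$.
\end{lemma}

\begin{proof}
Monotonicity and (D1) are clear. Let $\sigma \prec \tau$. If their line is old, then by (B2) the two cells lie in the same bricks, and so lose the same variables. We keep the old pivot, and (D2) persists. If their line is not old, then $V(\sigma) = V(\tau)$. By (B3), at most one labelled brick $B$ contains $\sigma$ but not $\tau$. If there is one, then $V^-(\tau) \setminus V^-(\sigma) = \{\alpha_B\}$, and we take $\alpha_B$ as the pivot. Otherwise $V^-(\sigma) = V^-(\tau)$, and the pivot is $0$.

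We now check (D3). Suppose first that $e$ lies on an old line. We need only see that the variable $q$ or $z$ which is required to be visible on $e$ has not been removed. Let $B \supset e$ be labelled. Then $z \neq \alpha_B$, since $z$ occurs in an equation of $\tau$. Also $q \neq \alpha_B$, since $q \notin V(w)$.

Suppose instead that $e$ does not lie on an old line. If $p = \alpha_B$, then $e$ lies in a side of $B$ and $f$ leaves $B$, so $q = p$. Otherwise $p = 0$, and we may assume that $q = \alpha_B$, where $w \in B$ and $f \not\subset B$. Then $\tau \not\subset B$. As $p = 0$, it follows that $e \not\subset B$, and so $q \in V^-(e)$.
\end{proof}

Fix an alphabet $A$, and write $Z = \cD(A)^{(128)}$ and $Z^- = \cD^-(A)$. Restricting assignments gives a combinatorial map $\rho : Z \to Z^-$.

\begin{proposition}\label{prop:forget}
The map $\rho$ is a local isometry, and is peripheral.
\end{proposition}

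\begin{proof}
Let $y$ be a vertex of $Z$ over $w$, and let $\sigma$ be a cell containing $w$. Every variable removed from $V(\sigma)$ lies in $V(w)$, and occurs in no equation of $\sigma$. We deduce the following.
\begin{enumerate}
\item[$(\dagger)$] A cell of $Z^-$ over $\sigma$ containing $\rho(y)$ has at most one lift containing $y$. It has one if and only if it agrees with $y$ on $\alpha_B$ for every labelled brick $B$ which contains $w$ but not $\sigma$.
\end{enumerate}
A brick containing two adjacent edges of a square contains the square. So, by $(\dagger)$, a square lifts at $y$ whenever both of its edges at $\rho(y)$ do. Thus $\rho$ is a local isometry.

We now verify the hypotheses of Proposition~\ref{prop:criterion}, with $D = 512$. A chamber is the subdivision of a covering space of a component of $\cD(A)$. So its part over the open star of an old vertex is a disjoint union of open stars of old vertices. By (B1), a connected subcomplex of a chamber which lies over a single brick therefore has diameter at most $512$. It thus suffices to prove the following three claims.

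\begin{claim}
The intersection of two distinct chambers $C$, $C'$ lies over a single brick.
\end{claim}

\begin{proof}
A vertex of $C \cap C'$ determines two distinct vertices $y$, $y'$ of $Z$ with the same image in $Z^-$, lying over $w$, say. They disagree on $\alpha_B$ for some labelled brick $B \ni w$. Any edge of $C \cap C'$ at this vertex lifts at both $y$ and $y'$, and so lies over $B$ by $(\dagger)$. The two lifts still disagree on $\alpha_B$ at their other endpoints. Since $C \cap C'$ is connected, the claim follows by induction.
\end{proof}

\begin{claim}
If a hyperplane $H$ does not cross a chamber $C$, then $C \cap N(H)$ lies over a single brick.
\end{claim}

\begin{proof}
Take a vertex of $C \cap N(H)$, corresponding to a vertex $y$ of $Z$ over $w$. Let $\varepsilon$ be the edge at this vertex dual to $H$, lying over $f$, say. It is not in $C$, so it does not lift at $y$. By $(\dagger)$, there is a labelled brick $B$ containing $w$ but not $f$, such that $\varepsilon$ and $y$ disagree on $\alpha_B$.

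Let $\eta$ be an edge of $C \cap N(H)$ at the same vertex, lying over $e$. It spans a square with $\varepsilon$. If $e \not\subset B$, then $\eta$ gives $\alpha_B$ the same value as $\varepsilon$ does, which is impossible since $\eta$ lifts at $y$. So $e \subset B$. The edge of the square opposite $\varepsilon$ therefore also leaves $B$. It is dual to $H$, and disagrees on $\alpha_B$ with the other endpoint of the lift of $\eta$. Since $C \cap N(H)$ is connected, the claim again follows by induction.
\end{proof}

\begin{claim}
Every plane $F : \R^2 \to Z^-$ lifts to $Z$.
\end{claim}

\begin{proof}
Project $F$ to the torus, and lift the result to the universal cover of the torus. After possibly exchanging coordinates, we obtain a map of the form $(s,t) \mapsto (\gamma_1(s),\gamma_2(t))$, where each $\gamma_i$ is a bi-infinite edge path in a line. A \emph{fold} of $\gamma_i$ is a point where it reverses direction. Call a fold \emph{new} if the value of $\gamma_i$ there is not the coordinate of an old line.

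Suppose that $s$ is a new fold of $\gamma_1$. Each edge of $\{s\} \times \R$ lies over some edge $e$, and borders two squares which lie over a common square $\tau$. These are distinct in $Z^-$, as $F$ is locally injective. So $V^-(\tau) \neq V^-(e)$, and hence $e$ lies in a side of a brick which does not contain $\tau$. By (B3), consecutive edges give the same brick. Thus the whole of $\{\gamma_1(s)\} \times \gamma_2(\R)$ lies in a side of one brick. In particular, $\gamma_2(\R)$ is a compact interval shorter than an old edge, so its maximum or minimum is attained at a new fold. The same argument applies with $\gamma_1$ and $\gamma_2$ exchanged.

So, if there is any new fold, then $R = \gamma_1(\R) \times \gamma_2(\R)$ is a compact rectangle, with a horizontal side and a vertical side which do not lie on old lines. Every side of $R$ comes from a fold, and we have just seen that those coming from new folds are guarded. This contradicts Lemma~\ref{lem:no-trap}.

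Hence there are no new folds, and each $\gamma_i$ runs monotonically from one old coordinate to an adjacent one. It follows that, for each labelled brick $B$, every component $P$ of the preimage of $B$ in $\R^2$ is a compact rectangle. The squares and edges which meet $P$ but do not lie in $P$ form a connected ring. The variable $\alpha_B$ is visible all along this ring, and so takes a single value there. Give $\alpha_B$ this value on every cell of $P$. Doing so for all $B$ and $P$ defines the required lift.
\end{proof}

This completes the proof of the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reduce}}

By Proposition~\ref{prop:forget} and induction, it is enough to show that if $\cD$ has width $W > K$, then some labelling gives a design $\cD^-$ of smaller width.

Let $v$ be an old vertex on which at least $303$ variables are visible. By (D1), at most $4 \cdot 20 \cdot 3 = 240$ of them fail to be idle, so at least $63$ are idle. By (B1), a brick meets at most $9 \cdot 7 - 1 = 62$ other bricks. We can therefore greedily label all bricks at all such vertices.

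Let $\tau$ be an old square with $W \geq 307$ visible variables. By (D2), at least $303$ variables are visible on each corner of $\tau$. Every square of the subdivision of $\tau$ lies in a brick at one of these corners, and so loses a variable. Thus $\cD^-$ has width less than $W$. \qed

\section{A universal design}\label{sec:universal}

We now construct the second ingredient. Note that the same alphabet appears on both sides of the following statement.

\begin{theorem}\label{thm:universal}
There are an integer $\lambda \geq 2$ and a design $\cU$ on $\T_2^{(\lambda)}$ with the following property. Given designs $\cD_1, \ldots, \cD_k$ of width at most $K$, there are an alphabet $A$ and a peripheral combinatorial embedding
$$
\iota : \big(\cD_1(A) \sqcup \dots \sqcup \cD_k(A)\big)^{(\lambda)} \to \cU(A)
$$
which commutes with the projections to $\T_2$.
\end{theorem}

Here, a complex over $\T_n$ with $n$ even projects to $\T_2$ via the covering $\T_n \to \T_2$.

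\subsection{Codes}\label{sec:codes}

Let $\cD_1, \ldots, \cD_k$ be designs of width at most $K$. Number the vertices of their base tori by distinct positive integers, and fix an order on each set $V(w)$. Let $A$ be an alphabet in which these numbers remain distinct, and let $Y$ be the disjoint union of the $\cD_i(A)$.

Let $y$ be a cell of $Y$ over $\sigma$, and let $w$ be a vertex of $\sigma$. The \emph{code of $y$ at $w$} is the tuple consisting of:
\begin{itemize}
\item the number of $w$;
\item the values of the variables in $V(w)$, padded with zeros to make $K$ entries;
\item the value of $\pi(e,w)$, for each edge $e \subset \sigma$ containing $w$.
\end{itemize}

\begin{lemma}\label{lem:decode}
For each $\sigma$ and $w$ there are terms of depth at most $10$, independent of $A$, which do the following.
\begin{enumerate}
\item\label{d:values} They compute, from the code at $w$ of a cell $y$ over $\sigma$, the value of each variable in $V(\sigma)$. In particular, the code determines $y$, and they compute each entry of the code of $y$ at each other vertex of $\sigma$.
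\item\label{d:transport} Suppose that $\sigma$ is a square and $e = ww'$ is one of its edges. Let $f$, $f'$ be its other edges at $w$, $w'$. For a square $y$ over $\sigma$, they compute the value of $\pi(f',w') - \pi(f,w)$ from the code at $w$ of the edge of $y$ over $e$.
\item\label{d:tests} Suppose that $\sigma$ is a square. There are $K+22$ terms, called \emph{tests}, such that a tuple in $A^{K+3}$ beginning with the number of $w$ is the code at $w$ of a square over $\sigma$ if and only if all the tests vanish on it.
\end{enumerate}
\end{lemma}

\begin{proof}
The variables in $V(w)$ are entries of the code. If $e \subset \sigma$ is an edge at $w$, then (D2) expresses the variables in $V(e)$ by terms of depth at most $1$ in the code of the edge over $e$. If $\sigma$ is a square, then (D3) expresses $\pi(\sigma,e)$ by a term of depth at most $2$, and (D2) expresses the remaining variables by terms of depth at most $3$. This gives (\ref{d:values}).

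By (D3), each of $\pi(f,w)$ and $\pi(f',w')$ differs from $\pi(\sigma,e)$ either by $0$ or, up to sign, by a variable in $V(e)$. This gives (\ref{d:transport}).

For (\ref{d:tests}), substitute the terms from (\ref{d:values}) for the variables. Take as tests the padding entries, the difference between the two sides of each equation in $E(\sigma)$, and the difference between each of the last two entries and the pivot it is meant to record. These vanish exactly when the terms from (\ref{d:values}) define a square with the given code. There are at most $K+22$ of them, and we complete the list with zeros.
\end{proof}

\subsection{Programmable terms}

The terms in Lemma~\ref{lem:decode} depend on the designs $\cD_i$, but $\cU$ must not. We deal with this by storing the terms in the table $\star$.

\begin{lemma}\label{lem:universal-term}
For each finite list $\bx$ of variables there is a term $u(\bx;s_1,\ldots,s_l)$ with the following property. For every term $t(\bx)$ of depth at most $10$ there are integers $m_1, \ldots, m_l$ such that $u(\bx;m_1,\ldots,m_l)$ and $t(\bx)$ define the same function over every alphabet.
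\end{lemma}

\begin{proof}
For terms of depth $0$, take $u_0 = s_0 + \sum_i s_i x_i$. Given $u_d$ which works for depth at most $d$, let $u'$ and $u''$ be copies of $u_d$ with disjoint sets of parameters. With four further parameters, set
$$
u_{d+1} = s \times u' + s' \times u'' + s'' \times (u' \times u'') + s''' \times (u' \star u'').
$$
This works for depth at most $d+1$, so we take $u = u_{10}$.
\end{proof}

Let $c$ be the first variable of $\bx$. A \emph{programmable term} in $\bx$ is a term
$$
u(\bx; c \star i_1, \ldots, c \star i_l),
$$
where $i_1, \ldots, i_l$ are distinct positive integers, called its \emph{addresses}.

Suppose that we have finitely many programmable terms with disjoint sets of addresses, and that $N$ exceeds every address. For each of these terms and each value of $c$ in $\Z/N\Z$, prescribe a term of depth at most $10$. Define each $c \star i_j$ to be the corresponding integer $m_j$ from Lemma~\ref{lem:universal-term}, and extend $\star$ arbitrarily. Over the resulting alphabet, every programmable term agrees with the prescribed term for every value of $c$. The prescribed terms may themselves involve $\star$. This is not circular, since the integers $m_j$ do not depend on the alphabet.

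\subsection{Construction of the design}

We work on $\T_2$, whose cells and grid lines we call \emph{coarse}, and subdivide at the end. Each variable $x$ of $\cU$ is given an open rectangle $R(x) \subset \T_2$ with rational coordinates, on which it will be visible. A side of $R(x)$ is \emph{free} if it does not lie on a coarse line.

\medskip\noindent\textbf{Code variables.} At each coarse vertex $v$ we introduce variables $c^v, r_1^v, \ldots, r_K^v$, each with a rectangle of the form $v + (-L,L)^2$. We also introduce a \emph{direction variable} for each of the four coarse edges at $v$. The one for the edge pointing to the right has a rectangle of the form
$$
v + (0,L) \times (-M,M),
$$
and the other three have rotated rectangles of the same form. The numbers $L \in (0.7,0.8)$ and $M \in (0.6,0.7)$ are chosen separately for each variable, and are all distinct.

For a coarse cell $Q$ and a vertex $v$ of $Q$, let $\bx(Q,v)$ be the list consisting of $c^v, r_1^v, \ldots, r_K^v$ and the direction variables at $v$ of the edges contained in $Q$. This list is meant to hold a code at $v$. Observe that the only code variables whose rectangles meet the interior of $Q$ are those in the lists $\bx(Q,v)$. Also, each point in the interior of $Q$ lies in the rectangles of all members of $\bx(Q,v)$, where $v$ is a nearest vertex of $Q$.

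\medskip\noindent\textbf{Sites.} A \emph{site} is a closed, possibly degenerate, rectangle $S$. It comes with a list of code variables called its \emph{inputs}, a new variable $z$ called its \emph{output}, and one or two equations. Cut each free side of the rectangle of each code variable into closed segments, at the points where it crosses a line with coordinate in $\frac12 + \Z$. Each segment either misses the coarse lines, or crosses a coarse edge, or ends on a coarse edge. There are four kinds of site.

\begin{enumerate}
\item[(S1)] Let $x$ be a code variable at $v$, and $S$ one of its segments which misses the coarse lines. Then $S$ lies in a coarse square $Q$. Let $v'$ be the corner of $Q$ opposite $v$. The inputs are $\bx(Q,v')$, and the equation is $x = z$.

\item[(S2)] Let $x$ be a code variable at $v$, and $S$ one of its segments which crosses a coarse edge $e = vv'$. Then $x$ belongs to $\bx(e,v)$. The inputs are $\bx(e,v')$, and the equation is $x = z$.

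\item[(S3)] Let $Q$ be a coarse square and $e$ one of its edges. Choose coordinates so that $Q = [0,1]^2$, and $e$ joins $v = (0,0)$ to $v' = (1,0)$. Let $p$, $p'$ be the direction variables at $v$, $v'$ pointing upwards, with half-widths $M$, $M'$. The site is
$$
S = [1-M',M] \times [0,\tfrac12].
$$
The inputs are $\bx(e,v)$, and the equations are $p' = p+z$ and $p = p'-z$.

\item[(S4)] For each coarse square $Q$, fix a corner $v_Q$, and take as sites $K+22$ distinct rational points within $0.01$ of the centre of $Q$. The inputs are $\bx(Q,v_Q)$, and the equation is $z = 0$.
\end{enumerate}

The segments which end on a coarse edge are exactly the sides of the sites (S3) perpendicular to $e$. From the ranges of $L$ and $M$, every site lies in the rectangles of all of its inputs.

\medskip\noindent\textbf{Auxiliary variables.} For each site $S$, choose a programmable term in its inputs, using disjoint sets of addresses for different sites. Using new variables, break it up into equations
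$$
z_1 = t_1, \quad \ldots, \quad z_h = t_h,
$$
where $t_j$ involves only the inputs and $z_1, \ldots, z_{j-1}$, and $z_h = z$ is the output. Choose open rectangles
$$
R(z_1) \supset R(z_2) \supset \dots \supset R(z_h) \supset S,
$$
each containing the closure of the next. We take $R(z_1)$ to lie within $0.01$ of $S$, with its closure inside the rectangles of the inputs. We can arrange that all sides of these new rectangles are free, and that the free sides of all rectangles $R(x)$, code or auxiliary, lie on pairwise distinct lines.

\medskip\noindent\textbf{Subdivision.} Consider the coarse lines, together with the lines bounding all sites and all rectangles $R(x)$. Choose a multiple $\lambda$ of $1000$ such that all of these are grid lines of $\T_2^{(\lambda)}$, and no cell of $\T_2^{(\lambda)}$ meets two of them which are parallel. We call the cells of $\T_2^{(\lambda)}$ \emph{fine}.

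A variable $x$ is visible on a fine cell if the interior of that cell lies in $R(x)$. To \emph{impose} an equation along a set means to put it in $E(\sigma)$ for every fine cell $\sigma$ which meets the set, and on which all variables of the equation are visible. We impose the equations of each site along that site, and each equation $z_j = t_j$ along the boundary of $R(z_j)$.

\begin{lemma}\label{lem:U-design}
With suitable pivots, this defines a design $\cU$. The pivot of a pair is $0$ unless its line is coarse.
\end{lemma}

\begin{proof}
Monotonicity is clear. A fine cell meets at most two free sides, and each of these contributes at most two equations other than those of type (S3). It carries at most eight equations of type (S3), coming from the coarse square containing it, and at most one of type (S4). So (D1) holds.

Let $\sigma \prec \tau$, with line $\ell$. If $x \in V(\tau) \setminus V(\sigma)$, then $R(x)$ has a side on $\ell$, and the interior of $\sigma$ lies in the interior of that side.

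Suppose that $\ell$ is not coarse, and set the pivot to be $0$. There is at most one such $x$. If it is auxiliary, then its defining equation is as required in (D2). Otherwise, $\sigma$ lies in a segment of $x$, and the corresponding site supplies an equation with left side $x$. The output of this site is visible on $\sigma$. In case (S3) so is the other direction variable, since $1-M' < M$ and the interior of $\sigma$ misses the coarse edge. Thus (D2) holds, and (D3) holds with $p = q = 0$.

Suppose that $\ell$ is coarse. The only candidates for $x$ are the direction variables at the two coarse vertices of $\ell$ which point to the side containing $\tau$. Their half-widths exceed $\frac12$, so at least one of them is visible on $\tau$. Choose such a variable as the pivot. If both are visible on $\tau$, then $\sigma$ lies in a site of type (S3). Its output is visible on $\sigma$, and both of its equations lie in $E(\tau)$. This gives (D2). It also gives (D3), since the pivots $p$ and $q$ there are among these two variables, and both are visible on the square.
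\end{proof}

\subsection{Proof of Theorem~\ref{thm:universal}}

Let $\cD_1, \ldots, \cD_k$ be given, and number their vertices as in Section~\ref{sec:codes}. Choose $N$ larger than all of these numbers and all addresses used in $\cU$.

We first define the table $\star$ on $A = \Z/N\Z$. Consider a site whose inputs are variables at the coarse vertex $v$. Suppose that $c \in A$ is the number of a vertex $w$ lying over $v$. Each coarse cell at $v$ lifts to a unique cell at $w$, so the code variables for this coarse cell correspond to entries of codes. For this value of $c$, we prescribe the following term from Lemma~\ref{lem:decode}:
\begin{itemize}
\item for (S1) and (S2), the term which computes the entry corresponding to $x$;
\item for (S3), the term which computes the difference corresponding to $p'-p$;
\item for the $j$-th site of type (S4) in $Q$, the $j$-th test.
\end{itemize}
For all other values of $c$, we prescribe the constant $1$. This determines the alphabet $A$. Write $Y = \bigsqcup_i \cD_i(A)$ and $U = \cU(A)$.

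We next define $\iota : Y^{(\lambda)} \to U$. Let $y$ be a cell of $Y$ over a coarse cell $Q$, and let $\sigma$ be a fine cell whose interior lies in the interior of $Q$. Give each code variable visible on $\sigma$ the value of the corresponding entry of a code of $y$. If an auxiliary variable $z_j$ is visible on $\sigma$, then so are the inputs of its site and $z_1, \ldots, z_{j-1}$, and we give it the value dictated by its defining equation. By our choice of $\star$, this assignment satisfies $E(\sigma)$. The code of a face of $y$ is part of a code of $y$, so these assignments are compatible with restriction, and define a combinatorial map $\iota$. Some complete list $\bx(Q,v)$ is visible on $\sigma$, and a code determines its cell, so $\iota$ is injective.

It remains to show that $\iota$ is peripheral. Call a vertex or edge of $U$ \emph{inner} if it does not lie over a coarse line. By (D2) and Lemma~\ref{lem:U-design}, a square of $U$ over a given fine square is determined by any one of its inner edges or inner vertices. In particular, an inner edge lies in at most two squares, one on each side. Call two squares \emph{neighbours} if they share an inner edge, and call the classes of the equivalence relation this generates \emph{sheets}. The image under $\iota$ of each square of $Y$ is a sheet.

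\begin{claim}
Every other sheet has an inner edge which lies in only one square.
\end{claim}

\begin{proof}
Let $\Sigma$ be a sheet with no such edge, lying over the coarse square $Q$. Every path of adjacent fine squares in $Q$ then lifts uniquely to $\Sigma$, once its first square is lifted. The path encircling an interior fine vertex lifts to a closed path, since all squares of the lift share an inner vertex. As $Q$ is simply connected, $\Sigma$ has exactly one square over each fine square of $Q$.

Each rectangle $R(x)$ meets the interior of $Q$ in a connected set, so each variable takes at most one value on $\Sigma$. These values satisfy the equations of the sites (S4) in $Q$, and the defining equations of their auxiliary variables. Hence the programmable terms of these sites vanish on the values of $\bx(Q,v_Q)$. So the first of these values is the number of a vertex over $v_Q$, and by Lemma~\ref{lem:decode}(\ref{d:tests}) they form the code of a square $y$ of $Y$ over $Q$. The only variables visible on the fine square in the corner $v_Q$ of $Q$ are those of $\bx(Q,v_Q)$. Thus $\Sigma$ shares a square with $\iota(y)$, and so is equal to it.
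\end{proof}

We may therefore collapse each sheet outside the image of $\iota$, starting from the edge given by the claim and following a spanning tree of the neighbour relation. This removes no cell of the image. So $U$ deformation retracts onto the union of $\iota(Y^{(\lambda)})$ and a finite graph. The fundamental group of each component of $U$ is then the free product of a free group with the fundamental groups of the components of $Y$ which it contains. Hence $\iota$ is peripheral. \qed

\section{Self-similar groups}

We now put the two ingredients together.

\subsection{Proof of Theorem~\ref{thm:main}}

Realisations need not be connected, so we begin with a small adjustment. Over the square $P = [0,0.1]^2 \subset \T_2$, the design $\cU$ has no equations, and the only visible variables are the $K+3$ members of $\bx([0,1]^2,0)$. All of these are idle at each fine vertex in the interior of $P$. Assign a different such vertex to each variable, and use that variable to label one brick there. Leave all other bricks unlabelled, and let $\cU^-$ be the resulting design.

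For any alphabet $A$, the part of $\cU(A)$ over $P$ is a union of copies of $P$, indexed by $A^{K+3}$. If two indices differ in one coordinate, then the images of the two copies meet in $\cU^-(A)$. In particular, all vertices of $\cU(A)$ over the origin map into one component of $\cU^-(A)$.

Apply Theorem~\ref{thm:reduce} to $\cU^-$ to obtain a design $\cD$ of width at most $K$. No alphabet has been chosen so far. Now apply Theorem~\ref{thm:universal} to the list consisting of $a$ copies of $\cD$ and $b$ copies of the empty design, and let $A$ be the resulting alphabet. Write $X = \cD(A)$, which is compact and non-positively curved by Proposition~\ref{prop:npc}. Let $Y$ be the disjoint union of $a$ copies of $X$ and $b$ tori. Composing the maps from Theorem~\ref{thm:universal}, Proposition~\ref{prop:forget}, and Theorem~\ref{thm:reduce}, suitably subdivided, we obtain a locally injective, peripheral, combinatorial map
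$$
\varphi : Y^{(\Lambda)} \to X
$$
for some $\Lambda \geq 2$.

Every component of $Y$ which contains a square has a vertex over the origin of $\T_2$. So $\varphi$ maps all such components into a single component $X_0$ of $X$. The complex $\cU(A)$ has squares over $P$, so $X$ and $Y$ contain squares, and hence so does $X_0$. Let $G = \pi_1(X_0)$.

Any component of $X$ other than $X_0$ receives only graphs under $\varphi$. Its fundamental group is thus hyperbolic relative to free groups, and so is hyperbolic. The component $X_0$ receives the $a$ copies of $X_0$, the $b$ tori, and some copies of other components of $X$. By Proposition~\ref{prop:rh}(\ref{rh:refine}), we may delete the groups of the last kind from the resulting peripheral structure. So $G$ is hyperbolic relative to $a$ copies of $G$ and $b$ copies of $\Z^2$.

Finally, $\varphi$ restricts to a locally injective combinatorial map $X_0^{(\Lambda)} \to X_0$. Applying it repeatedly to a square gives locally injective combinatorial maps $[0,\Lambda^j]^2 \to X_0$ for all $j$. By compactness, $X_0$ contains a plane. This lifts to an isometrically embedded Euclidean plane in the universal cover, so $G$ is not hyperbolic. \qed

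\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:bdm}]
Let $G$ be given by Theorem~\ref{thm:main} with $a = b = 1$. As the fundamental group of a compact, non-positively curved complex, it is finitely presented and torsion-free. Its two peripheral subgroups are infinite and have finite intersection, so they are proper, and $G$ is relatively hyperbolic. Applying Proposition~\ref{prop:rh}(\ref{rh:refine}) repeatedly, for every $k$ we obtain a peripheral structure
$$
\cP_k = \{G_k, H_1, \ldots, H_k\}, \qquad G_k \cong G, \quad H_i \cong \Z^2.
$$
This proves (1).

Suppose that a peripheral structure $\cQ$ refines $\cP_k$. Each $H_i$ is undistorted and NRH, so it is conjugate into some $Q_i \in \cQ$ by Proposition~\ref{prop:rh}(\ref{rh:nrh}). In turn, $Q_i$ is conjugate into a member of $\cP_k$. By Proposition~\ref{prop:rh}(\ref{rh:malnormal}), this member is unique and is equal to $H_i$. So the $Q_i$ are pairwise distinct, and $|\cQ| \geq k$. Since $\cQ$ is finite, it cannot refine every $\cP_k$. This proves (2).

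By Proposition~\ref{prop:rh}(\ref{rh:malnormal}) and (\ref{rh:nrh}), a peripheral structure whose infinite members are NRH refines every other. So (3) follows from (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:one-ended}]
Let $G$ be as in Corollary~\ref{cor:bdm}. By the theorems of Grushko and Stallings, $G$ is the free product of a finitely generated free group and finitely many one-ended groups, each of which is torsion-free and finitely presented. If all of these were peripherally accessible, then so would $G$ be, by Proposition~\ref{prop:rh}(\ref{rh:refine}). So one of them is not.
\end{proof}

\end{document}
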